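# Every large Latin square of order $n$ is a union of $n+2$ partial transversals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all sufficiently large $n$, every Latin square of order $n$ can be partitioned into at most $n+2$ partial transversals. This is sharp for every even $n$, and it proves the conjecture of Cavenagh–Kuhl and Besharati–Goddyn–Mahmoodian–Mortezaeefar for all large even orders. The best previous bound was $n+O(n^{2/3-1/100})$. As a consequence we determine the chromatic number of the Cayley table of every large finite group. The same proof establishes the Meszka–Nedela–Rosa conjecture on the chromatic index of Steiner triple systems for all large orders.

## 1. Introduction

A *partial transversal* of a Latin square $L$ is a set of cells no two of which share a row, column or symbol. The *chromatic number* $\chi(L)$ is the least number of partial transversals covering $L$. If $L$ has order $n$, then $\chi(L)\ge n$, with equality exactly when $L$ has an orthogonal mate. Cavenagh and Kuhl [6] and Besharati, Goddyn, Mahmoodian and Mortezaeefar [1] conjectured that $\chi(L)\le n+2$ always, and that $\chi(L)\le n+1$ for odd $n$.

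**Previous results.** For arbitrary squares, the Pippenger–Spencer theorem [18] gives $\chi(L)\le n+o(n)$. The error was reduced to $O(n^{2/3}\log^4n)$ by Molloy and Reed [15], and to $O(n^{2/3-1/100})$ by Kang, Kühn, Methuku and Osthus [12]. Bowtell and Montgomery [2] showed that almost all Latin squares have $\chi(L)=n$.

For Cayley tables, Goddyn, Halasz and Mahmoodian [9] proved the conjecture for abelian groups, and the bound $3n/2$ for all groups of order $n\ge3$. Shokri and Akbari [19] recently settled dihedral groups.

**Theorem 1.** *For all sufficiently large $n$, every Latin square $L$ of order $n$ satisfies $\chi(L)\le n+2$.*

Since $(n+1)(n-1)<n^2$, every large square without a transversal has chromatic number exactly $n+2$. Combining this with the Hall–Paige conjecture, proved by Wilcox, Evans and Bray (see [9]), gives the following.

**Corollary 2.** *The Cayley table of a sufficiently large finite group $G$ has chromatic number $|G|+2$ if the Sylow $2$-subgroups of $G$ are cyclic and nontrivial, and $|G|$ otherwise.*

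The *chromatic index* of a Steiner triple system is the least number of matchings covering its triples.

**Theorem 3.** *For all sufficiently large $v$, every Steiner triple system of order $v$ has chromatic index at most $(v+3)/2$ if $v\equiv3\pmod 6$, and at most $(v+5)/2$ if $v\equiv1\pmod6$.*

These are the bounds conjectured by Meszka, Nedela and Rosa [14]. Both are attained infinitely often [4, 5]. The best previous bound was $v/2+O(v^{2/3-1/100})$ [12].

By averaging, Theorems 1 and 3 contain Montgomery's theorems [17] that large Latin squares have partial transversals of size $n-1$ and that large Steiner triple systems have matchings of size at least $(v-4)/3$. We do not use those results, so we obtain new proofs of them. We do not treat small orders. Nor do we prove the bound $n+1$ for odd $n$, which would imply Ryser's conjecture.

**Method and credit.** We set aside a sparse reserve, build an absorber for it, and colour everything else by the nibble. This scheme follows Delcourt and Postle [7], with regularity boosting as in [8]. As in Keevash's work [13], we first solve the absorption problem with signed coefficients and then remove the signs.

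To remove signs (Sections 3 and 4), we exchange cells between two colour classes, as in [2]. The exchanges are arranged along a robustly matchable template, an idea of Montgomery [16]. We find them by adapting Janzer's count of homomorphic cycles [10]; Janzer's work is also used to build gadgets in [3].

The main new part is the signed problem (Sections 5 and 6). An arbitrary Latin square may resemble an unknown abelian group, and we never identify that group. Instead we express every row, column and symbol in $O(\log n)$ "digits", whose short relations have a small generating set. This lets one colour class pass its defects to another, up to a single row, column and symbol. We route the defects through a hypercube so that they cancel. The two spare colours make room for the triples left behind.

## 2. Notation and tools

We prove both theorems together. Let $H=(V,E)$ be one of the following $3$-uniform hypergraphs.

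* **Case L:** a Latin square of order $n$. There are three *kinds* of vertex: rows, columns and symbols. Put $N=n$.
* **Case S:** a Steiner triple system of order $N=2n+1$. There is one kind of vertex, and the words row, column and symbol all mean "vertex".

We call the edges of $H$ *cells*. In both cases $H$ is $n$-regular, two vertices lie in at most one cell, and $|V|\le3n$. Put $q=n+2$ if $3$ divides $|V|$, and $q=n+3$ otherwise. We must colour $E$ properly with the colours $K=\{0,\dots,q-1\}$.

**Tiles.** A *slot* is a pair in $V\times K$. Cells and slots are *elements*, and $\Omega$ is the set of all elements. A *tile* is a $4$-set
$$[e,\alpha]=\{e\}\cup\{(v,\alpha):v\in e\}.$$
Two elements lie in at most one tile. A set is *tileable* if it is a disjoint union of tiles. A proper colouring is a family of disjoint tiles covering $E$.

**Vectors.** We identify sets and multisets with their multiplicity vectors. Vectors are integral unless called real. We write $|y|$ for the entrywise absolute value and $\|y\|$ for the $\ell_1$-norm. The linear map $\partial$ sends a cell to the sum of its vertices, and a tile to the sum of its elements.

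A vector on $V$ is *balanced* if its sums over the three kinds are equal (Case L), or if its sum is divisible by $3$ (Case S). A vector $y$ on $\Omega$ has a cell part $y_E$ and colour parts $y_\alpha\in\mathbb Z^V$. It is *divisible* if every $y_\alpha$ is balanced and $\sum_\alpha y_\alpha=\partial y_E$. Tileable sets are divisible.

We use two results from the literature. The first is a special case of "nibble with reserves".

**Theorem A** (Delcourt–Postle [7]). *There is $\eta\in(0,1)$ such that the following holds for large $\Delta$. Let $G_1\cup G_2$ be a $4$-uniform hypergraph on $R\sqcup R'$ with codegrees at most $1$. Suppose that every edge of $G_1$ lies in $R$, and every edge of $G_2$ has exactly one vertex in $R$. Suppose that every vertex of $R$ has $G_1$-degree between $(1-\Delta^{-1/3})\Delta$ and $\Delta$, and $G_2$-degree at least $\Delta^{1-\eta}$. Suppose also that every vertex of $R'$ has degree at most $\Delta$. Then some matching covers $R$.*

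**Theorem B** (Pippenger–Spencer [18]; see also [11]). *A $4$-uniform hypergraph with degrees at most $\Delta$ and codegrees $o(\Delta)$ has chromatic index at most $(1+o(1))\Delta$.*

**Parameters.** Put
$$\ell=\lceil\log_2n\rceil,\qquad \lambda=n/\ell^6,\qquad B=\lceil n^{\eta/10}\rceil,\qquad m=\lfloor |V|/(6B)\rfloor .$$
The notation $\tilde O$ hides a constant power of $\ell$, so $\tilde O(m)=o(\lambda)$. All estimates are uniform in $H$.

**Loads.** A *point* is a vertex or a colour. A cell *involves* its three vertices, a slot $(v,\alpha)$ involves $v$ and $\alpha$, and a tile involves its three vertices and its colour. The *load* of a multiset of elements or tiles at a point is the number of its members involving that point. The multiset is *thin* if all its loads are $\tilde O(m)$.

We often use the following observation. If a set $U$ has load at most $\mu$ at each point involved in an element $x$, then at most $3\mu$ tiles through $x$ meet $U\setminus\{x\}$.

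## 3. Trades

A *trade* is a pair $(M,M')$ of disjoint matchings of $H$, each with $2\ell$ cells, covering the same vertices. A *corner* is a pair $\{f,g\}$ of distinct intersecting cells; it spans five vertices. An *obstacle* $(Z,C)$ consists of a set $Z$ of at most $\lambda$ vertices and a set $C$ of cells with at most $\lambda$ through each vertex.

For $E'\subseteq E$, a corner $\{f,g\}$ is *$E'$-flexible* if, for every obstacle $(Z,C)$, some trade inside $E'$ has $f\in M$, $g\in M'$, no vertex in $Z\setminus(f\cup g)$, and no cell in $C\setminus\{f,g\}$.

**Lemma 4.** *For every $E'\subseteq E$, at most $n^3/\ell$ corners inside $E'$ are not $E'$-flexible.*

*Proof.* Suppose there are more. For each such corner $p$, fix an obstacle $(Z_p,C_p)$ witnessing its failure. Form a graph on the node set $V\times V$ as follows. Write $p=\{\{a,b,c\},\{a',b',c\}\}$, and represent it by an edge from $(a,a')$ to $(b,b')$ with *centre* $c$.

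Distinct corners give distinct edges. A step from a given node $(a,a')$ is determined by any one of $b,b',c$. So the maximum degree is at most $3n$, while the average degree is at least $n/(5\ell)$.

Say that this step *offends* an edge $p$ if one of $b,b',c$ lies in $Z_p$ or among the five vertices of $p$, or if one of the step's two cells lies in $C_p$. From any node, at most $3(\lambda+5)+4\lambda\le8\lambda$ steps offend a given $p$.

Let $w_j(x,z)$ count the walks of length $j$ from $x$ to $z$. Then $t_j=\sum_{x,z}w_j(x,z)^2$ counts the closed walks of length $2j$. It is the sum of the $2j$-th powers of the eigenvalues. Hence $t_j$ is log-convex, $t_0\le9n^2$, and $t_\ell\ge(n/(5\ell))^{2\ell}$. Therefore
$$t_\ell/t_{\ell-1}\ge(t_\ell/t_0)^{1/\ell}\ge n^2/(125\ell^2).$$

For a step $x\to y$, let $u(x,y,z)$ count the walks of length $\ell$ from $z$ to $x$ that contain an edge offended by this step. Then $u(x,y,z)\le w_\ell(x,z)$ and $\sum_yu(x,y,z)\le8\lambda\ell\, w_\ell(x,z)$. By Cauchy–Schwarz, the number of closed $2\ell$-walks whose first step offends one of the $\ell$ cyclically preceding edges is
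$$\sum_{x\to y,\;z}u(x,y,z)\,w_{\ell-1}(y,z)\le(8\lambda\ell\, t_\ell)^{1/2}(3n\,t_{\ell-1})^{1/2}=O(\ell^{-3/2})\,t_\ell .$$
There are only $4\ell$ rotations and reflections. So there is a closed $2\ell$-walk in which, in either direction, no step offends any of the preceding $\ell$ edges.

Let its nodes be $(a_i,a_i')$ and its centres $c_i$, for $i\in\mathbb Z_{2\ell}$. Fix any edge $p$ of the walk. The $\ell$ steps following $p$ in each of the two directions traverse every other edge and enter every node not on $p$. Hence all the other vertices avoid both $Z_p$ and the five vertices of $p$, and all the other cells avoid $C_p$. In particular, the $6\ell$ vertices $a_i,a_i',c_i$ are distinct.

Put $f_i=\{a_i,a_{i+1},c_i\}$ and $g_i=\{a_i',a_{i+1}',c_i\}$. Let $M$ consist of the $f_i$ with $i$ even and the $g_i$ with $i$ odd, and let $M'$ consist of the rest. This trade contradicts the choice of the obstacle for $\{f_0,g_0\}$. ∎

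Put $E_0=E$. Let $E_{i+1}$ consist of the cells of $E_i$ lying in at most $n/10$ corners of $H$ that are not $E_i$-flexible. At most $n^3/\ell+3n|E\setminus E_i|$ corners are not $E_i$-flexible. By induction, $|E\setminus E_4|=O(n^2/\ell)$.

For every obstacle $(Z,C)$ the following hold.

* **(T1)** Given one, two or three cells of $E_{i+1}$ through a vertex $v$, some cell $g\ni v$ forms an $E_i$-flexible corner with each of them, lies outside $C$, and has its other two vertices outside $Z$.
* **(T2)** For each $e\in E_{i+1}$, some trade inside $E_i$ has $e\in M$, no vertex in $Z\setminus e$, and no cell in $C\setminus\{e\}$.

Indeed, (T1) excludes at most $3(n/10+1)+2\lambda<n$ cells through $v$, and (T2) follows from (T1).

All but $o(n)$ vertices lie in at most $n/\sqrt\ell$ cells outside $E_4$. Choose a balanced set $V^*$ of $|V|-o(n)$ such vertices, and call them *good*. A cell is good if it belongs to $E_4$ and its vertices are good. A slot is good if its vertex is, and a tile is good if its cell is. Everything else is *bad*. **Each good vertex lies in only $o(n)$ bad cells.**

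## 4. Removing signs

**Lemma 5.** *Consider a list of tasks, each asking for a set of $O(\ell)$ elements. Each task has a nonempty set of* anchor *points, and each point anchors $\tilde O(m)$ tasks. Suppose that, for every $U\subseteq\Omega$ with loads at most $\lambda/3$ and every set $Z$ of at most $\lambda/3$ points, each task can be done with elements outside $U$ that involve no point of $Z$ other than its anchors.*

*Then, for any thin set $U_0$, the tasks can be done with pairwise disjoint sets whose union is thin and disjoint from $U_0$.*

*Proof.* Do the tasks in turn. Let $U$ consist of $U_0$ and the elements chosen so far, and let $Z$ be the $\lfloor\lambda/3\rfloor$ points of highest load. The sum of all loads is always $\tilde O(nm)$, so a point outside $Z$ has load $\tilde O(m)$. While a point is in $Z$, its load grows only through the tasks it anchors. Thus all loads remain $\tilde O(m)<\lambda/3$. ∎

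**Proposition 6.** *Let $U_0\subseteq\Omega$ be thin, and let $\mathcal Q$ be a thin multiset of tiles with cells in $E_2$. There is a thin set $A\subseteq\Omega\setminus U_0$ such that $A\cup Y$ is tileable whenever $Y\subseteq U_0$ and $Y=\partial\Phi$ for some integer combination $\Phi$ of tiles with $|\Phi|\le\mathcal Q$. In particular, $A$ is tileable.*

*Proof.* **Step 1: selectors.** For $1\le d<n$ we construct a bipartite graph with $O(d\ell)$ edges and maximum degree at most $3$. It has $2d+1$ *terminals* on the left, each of degree at most $2$. Deleting any $d$ terminals will leave a graph with a perfect matching.

Take the digraph on $\{0,\dots,2d\}\times\{0,\dots,\ell\}$ with arcs from $(i,t)$ to $(i,t+1)$ and to $(i-2^t,t+1)$, where these nodes exist. For any $i_0<\dots<i_d$, the paths
$$t\mapsto\bigl(j+2^t\lfloor(i_j-j)/2^t\rfloor,\ t\bigr)\qquad(0\le j\le d)$$
join $(i_j,0)$ to $(j,\ell)$. They are disjoint because $i_j-j$ is nondecreasing.

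Take a left copy of each node with $t<\ell$. Take a right copy of each node with $0<t<\ell$, and of $(0,\ell),\dots,(d,\ell)$. Join the two copies of each node. For each arc, join the left copy of its tail to the right copy of its head, if there is one. The terminals are the left copies of the nodes $(i,0)$. The arcs of the paths, together with the edges joining the two copies of unused nodes, give the required matchings.

**Step 2: a template.** We build a $4$-uniform hypergraph $F$ of maximum degree at most $3$, with a map $\pi$ from its nodes to $\Omega$ that takes each edge bijectively to a tile.

For each member of $2\mathcal Q$, take an edge on four new nodes, called *ports*, mapped onto that tile. Suppose that the element $x$ lies in $d_x\ge1$ members of $\mathcal Q$. Use the $2d_x$ ports over $x$ and one new *root* $\rho_x$ as the terminals of a selector, and map all its left nodes to $x$. Choose a member $\tau_x\ni x$ of $\mathcal Q$ uniformly at random. Replace each right node of the selector by three nodes mapped onto $\tau_x\setminus\{x\}$. Each selector edge thereby becomes an edge of $F$ over $\tau_x$.

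The multiset $\sum_xd_x\tau_x$ has expectation $4\mathcal Q$, and its summands are independent and of size $\tilde O(m)$. By Chernoff's bound we may assume that it is thin. Then the images of the edges of $F$ form a thin multiset.

Let $Y=\partial\Phi$ be as in the statement. Select port edges according to the multiset $\mathcal Q-\Phi$, which lies between $0$ and $2\mathcal Q$. They cover $d_x-Y(x)$ ports over $x$. If we also delete $\rho_x$ when $x\in Y$, each selector loses exactly $d_x$ terminals. Hence
$$F-\{\rho_x:x\in Y\}\ \text{ has a perfect matching.}\tag{1}$$

**Step 3: gadgets.** We construct a set $U_a$ for each edge $a$ of $F$, a set $P_u$ for each node $u$, and a set $U_{a,u}$ for each incidence $u\in a$. These sets will be pairwise disjoint, and their union $A$ will be thin and disjoint from $U_0$. Each $U_a$ will contain four disjoint triples $P_{a,u}$, one for each $u\in a$. We require:

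* (i) $P_u\cup\{\pi(u)\}$ is a tile;
* (ii) $U_a$ and $U_a\setminus\bigcup_{u\in a}P_{a,u}$ are tileable;
* (iii) $U_{a,u}\cup P_u$ and $U_{a,u}\cup P_{a,u}$ are tileable.

This suffices. Take the matching in (1). For an edge $a$ in it, tile $U_a$ and the four sets $U_{a,u}\cup P_u$. For any other edge $a$, tile $U_a\setminus\bigcup_uP_{a,u}$ and the four sets $U_{a,u}\cup P_{a,u}$. What remains of $A\cup Y$ is the union of the tiles $P_{\rho_x}\cup\{x\}$ for $x\in Y$.

The *double* of a trade $(M,M')$ in colours $\alpha\ne\beta$ consists of its cells and the slots of these two colours at its vertices. It has two tilings. The first gives $M$ colour $\alpha$ and $M'$ colour $\beta$, and the second does the reverse.

We apply Lemma 5 three times, each time avoiding $U_0$ and everything already chosen. Given its sets $U,Z$ and at most two colours, we use the obstacle formed by the cells in $U$, the vertices in $Z$, and the vertices whose slot in one of these colours lies in $U$. A colour is *fresh* for a set of at most five vertices if it is outside $Z$ and its slots at these vertices are outside $U$. All but at most $2\lambda$ colours are fresh.

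*Edges.* Let $\pi(a)=[e,\alpha]$, and take its points as anchors. Choose $\beta\neq\alpha$ fresh for $e$. By (T2), choose a trade inside $E_1$ with $e\in M$. Let $U_a$ be its double in $\alpha,\beta$, minus $[e,\alpha]$.

In the second tiling, the four elements of $[e,\alpha]$ lie in four different tiles: $[e,\beta]$, and three tiles $[f,\alpha]$ with $f\in E_1$. Let $P_{a,u}$ be the one containing $\pi(u)$, with $\pi(u)$ removed. The two tilings give (ii).

*Nodes.* The anchors are the points of $\pi(u)$. If $\pi(u)$ is a cell $e$, let $P_u=e\times\{\gamma\}$ with $\gamma$ fresh for $e$. If $\pi(u)=(v,\alpha)$, the sets $P_{a,u}$ come from at most three cells $f\in E_1$ through $v$. By (T1), choose $g\ni v$ forming an $E_0$-flexible corner with each of them, and let $P_u=[g,\alpha]\setminus\{(v,\alpha)\}$.

*Incidences.* The anchors are the points involved in $P_u\cup P_{a,u}$. These triples are disjoint parts of a thin set, and each serves at most three incidences. So each point anchors $\tilde O(m)$ tasks.

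Consider the two tiles $P_{a,u}\cup\{\pi(u)\}$ and $P_u\cup\{\pi(u)\}$. If they are $[e,\beta]$ and $[e,\gamma]$, then $\beta\ne\gamma$, and we double in $\beta,\gamma$ a trade through $e$ given by (T2). If they are $[f,\alpha]$ and $[g,\alpha]$, choose $\beta\ne\alpha$ fresh for $f\cup g$, and double in $\alpha,\beta$ a trade given by the flexibility of $\{f,g\}$. In both cases the two tiles belong to opposite tilings. Deleting both from the double gives a set $U_{a,u}$ satisfying (iii). ∎

## 5. Channels

The *cost* of $y\in\mathbb Z^{V^*}$ is the least value of $\|\phi\|$ over integer combinations $\phi$ of good cells with $\partial\phi=y$. It is infinite if there is no such $\phi$. Cost is subadditive.

Let $u,u'$ be good vertices of the same kind, possibly equal. A *link* between them is a labelled pair of good cells $\{u,c,r\}$, $\{u',c,r'\}$. It shows that
$$\operatorname{cost}\bigl((u-u')-(r'-r)\bigr)\le2.\tag{2}$$
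In Case L, we first prescribe one of the other two kinds for $r$ and $r'$. In both cases there are then $N-o(n)$ links between $u$ and $u'$, and a link is determined by either of $r,r'$.

**Lemma 7.** *Let $y$ have finite cost, and let $Z$ be a set of at most $\lambda$ vertices. Then $y=\partial\psi$, where $\psi$ is supported on $E_2$, $\|\psi\|=O(\ell\operatorname{cost}(y))$, and each $v\in Z$ lies in at most $|y(v)|$ members of the multiset $|\psi|$.*

*Proof.* Write $y$ as the boundary of a list of $\operatorname{cost}(y)$ signed good cells. Using (T2) inside $E_3$, replace each cell $e$ by $M'-(M\setminus\{e\})$, which has the same boundary. Now at most $3\operatorname{cost}(y)$ cells of the list meet $Z$, each in a single vertex.

Suppose that two of them, $f$ and $f'$, have opposite signs and contain the same $v\in Z$. By (T1), choose $g\ni v$ that forms an $E_2$-flexible corner with both and has no other vertex in $Z$. Trades through these corners express $\partial(f-g)$ and $\partial(g-f')$ using $O(\ell)$ signed cells of $E_2$ that miss $Z$. Replace $f-f'$ by those cells.

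Repeat this while possible. At the end, all cells through any $v\in Z$ have the same sign, so there are exactly $|y(v)|$ of them. ∎

**Lemma 8 (digits).** *For every set $Z$ of at most $\lambda$ vertices, there are a set $W\subseteq V^*\setminus Z$ of size $O(\ell)$ and a homomorphism $D:\mathbb Z^{V^*}\to\mathbb Z^W$ such that $\operatorname{cost}(v-Dv)=O(\ell)$ for all $v\in V^*$.*

*Proof.* First ignore $Z$. Put one good symbol $s$ in $W$, and set $Ds=s$. Let $I$ be the set of good symbols on which $D$ is already defined, and $I'$ the set of the other good symbols.

There are at least $0.9N|I||I'|$ links with $u\in I$, $u'\in I'$ and $r,r'$ rows. Some pair $(r,r')$ therefore occurs in at least
$$0.9|I||I'|/N\ge0.4\min(|I|,|I'|)$$
of them. These links have distinct $u'$, because $r'$ and $u'$ determine $c$, and then $r$ and $c$ determine $u$. Add $r,r'$ to $W$, and set $Du'=Du+r-r'$ for each of these links. By (2), $\operatorname{cost}(u'-Du')\le\operatorname{cost}(u-Du)+2$.

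After $O(\ell)$ rounds, $I'$ is empty. Do the same for each kind. Finally, for each $w\in W\cap Z$, choose a good cell $\{w,a,b\}$ with $a,b\notin Z$. Replace $w$ by $a,b$ in $W$, and by $-a-b$ in every value of $D$. ∎

A *channel* is a triple $(\alpha,\beta,b)$, where $\alpha,\beta$ are colours, its *ends*, and $b\ge0$ is a vector on $V^*$, its *capacity*. For $y\in\mathbb Z^V$, write $y\otimes\alpha$ for the vector on $\Omega$ with entries $y(v)$ at the slots $(v,\alpha)$ and zero elsewhere.

**Proposition 9.** *Let $\mu=\tilde O(m)$ be an integer. Let $(\alpha_i,\beta_i,b_i)$ be channels such that $\|b_i\|\le\mu$ for each $i$, $\sum_ib_i(v)\le\mu$ for each $v$, and each colour is an end of $O(\ell)$ channels.*

*Then there is a thin multiset $\mathcal Q$ of tiles with cells in $E_2$ with the following property. Whenever $|y_i|\le b_i$ and $\operatorname{cost}(y_i)\le\mu$ for all $i$, there is $\Phi$ with $|\Phi|\le\mathcal Q$ and*
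$$\partial\Phi=\sum_i(y_i\otimes\alpha_i-y_i\otimes\beta_i).$$

*Proof.* First consider one channel, of capacity $b$, and a set $Z$ of at most $\lambda$ vertices. Take $W$ and $D$ from Lemma 8. For each good cell $e$, the vector $D\partial e\in\mathbb Z^W$ has cost $O(\ell)$, and hence norm $O(\ell)$.

Choose a maximal set $\mathcal B$ of good cells such that the subset sums of $(D\partial e)_{e\in\mathcal B}$ are distinct. These sums have $O(\ell)$ coordinates, each of size $O(\ell n^2)$. Counting them gives $|\mathcal B|=O(\ell^2)$. By maximality, for every good cell $e$, the vector $D\partial e$ is a $\{0,\pm1\}$-combination of the vectors indexed by $\mathcal B$. So every $y$ of cost at most $\mu$ can be written as
$$y=(y-Dy)+Dy=\sum_vy(v)(v-Dv)+\sum_{e\in\mathcal B}c_e\,D\partial e,\qquad|c_e|\le\mu.$$

Apply Lemma 7 to write $v-Dv=\partial\psi_v$ and $D\partial e=\partial\psi_e$, and put
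$$Q=\sum_vb(v)|\psi_v|+\mu\sum_{e\in\mathcal B}|\psi_e|.$$
Every $y$ with $|y|\le b$ and cost at most $\mu$ equals $\partial\psi$ for some $|\psi|\le Q$. Also $\|Q\|=O(\mu\ell^4)$. Since $W\cap Z=\emptyset$, each $v\in Z$ lies in at most $b(v)$ members of $Q$.

Construct such multisets $Q_i$ for the $O(n\ell)$ channels in turn. Each time, let $Z$ be the $\lfloor\lambda\rfloor$ vertices of highest load so far. The total load is $\tilde O(nm)$, so a vertex outside $Z$ has load $\tilde O(m)$, and one channel adds $\tilde O(m)$ to it. While in $Z$, a vertex $v$ gains at most $\sum_ib_i(v)\le\mu$ in total. Thus $\sum_iQ_i$ is thin.

Let $\mathcal Q$ contain $[e,\alpha_i]$ and $[e,\beta_i]$ for every $i$ and every member $e$ of $Q_i$. Its load at each colour is also $\tilde O(m)$. If $y_i=\partial\psi_i$ with $|\psi_i|\le Q_i$, take $\Phi=\sum_{i,e}\psi_i(e)([e,\alpha_i]-[e,\beta_i])$. ∎

## 6. The signed problem

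### 6.1 Reducing a vector to a triple

A *ward* consists of three disjoint sets of equal size $(1+o(1))m$: one of good rows, one of good columns and one of good symbols. A *triple* of the ward has one vertex from each set, and need not be a cell.

A family of triples is *rich* if it has $(1+o(1))m^3/N$ members, each vertex lies in at most $(1+o(1))m^2/N$ of them, and each pair of vertices lies in at most one. A rich family has a member avoiding any given $m/2$ vertices.

**Lemma 10.** *The set $V^*$ can be partitioned into $2B$ wards with the following property. For every ward and every balanced $z\in\mathbb Z^{V^*}$, there is a rich family of triples $h$ of that ward with $\operatorname{cost}(z-h)=O(\|z\|+1)$.*

We call these triples *representatives* of $z$.

*Proof.* We first find good symbols $s,s'$ with $\operatorname{cost}(z-(s'-s))=O(\|z\|)$. After subtracting a suitable multiple of the boundary of one good cell, $z$ is a sum of at most $\|z\|$ differences of two good vertices of the same kind. By (2), each can be changed into a difference of symbols at cost at most $2$.

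Two symbol differences can be merged at cost at most $6$. Use (2) to change them into row differences $r_1-r_2$ and $r_3-r_4$. There are $N-o(n)$ choices for each of $r_2$ and $r_3$, so we can arrange that $r_2=r_3$. Then change $r_1-r_4$ back into a symbol difference. Repeating this gives $s$ and $s'$.

Now fix any good symbols $s,s'$. Let $\mathcal T(s,s')$ consist of the ordered triples $(r,c,t)$, of a row, a column and a symbol, for which there are a link between $s$ and $s'$ with rows $r,r'$ and a good cell $\{r',c,t\}$. By (2), the vector $r+c+t-(s'-s)$ has cost at most $3$. The family has $(1-o(1))N^2$ members, and any two entries of a member determine the third. In particular, only $O(N)$ members have a repeated entry.

Choose the wards uniformly at random, with sizes as equal as possible. For a given ward, the expected number of members of $\mathcal T(s,s')$ whose entries fall in its three respective sets is $(1+o(1))m^3/N$. Among members with one entry fixed, the expected number whose other two entries fall in their respective sets is at most $(1+o(1))m^2/N$.

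Swapping two vertices changes these counts by $O(N)$ and $O(1)$ respectively. By Azuma's inequality for random permutations, deviations of $n^{1.6}$ and $n^{0.6}$ respectively have probability $\exp(-\Omega(n^{0.2}))$. These deviations are negligible, since $m\ge n^{0.9}$. A union bound finishes the proof. ∎

### 6.2 Circulations in a cube

We use the integrality theorem for flows: a real flow with integer net outflows can be rounded up or down on each edge without changing the net outflows. A *square* is a $4$-cycle of the hypercube, regarded as a unit circulation.

**Lemma 11.** *An integer circulation on a hypercube with absolute values at most $\mu\in\mathbb N$ is an integer combination of squares with coefficients at most $2\mu$ in absolute value.*

*Proof.* We use induction on the dimension. Let $F_0,F_1$ be the restrictions of the circulation to two opposite facets, viewed as flows on the same smaller cube. Their sum is a circulation. Rounding half of it gives $F_0+F_1=G_0+G_1$, where $G_0,G_1$ are integer circulations bounded by $\mu$.

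For each edge $e$ of the smaller cube, subtract $(F_0-G_0)(e)$ times the square through the two copies of $e$. The restrictions become $G_0$ and $G_1$. Both are circulations, so the edges between the facets now carry zero flow. Apply induction in each facet. ∎

### 6.3 The construction

Pair the wards into *blocks* $V_j=V_j'\cup V_j''$, for $1\le j\le B$. Split $K$ into intervals $K_1,\dots,K_B$, called *groups*, as equal in size as possible. Each has $(2+o(1))m$ colours in Case L and $(3+o(1))m$ in Case S. In $K_j$ choose two colours, the *banker* $\beta_j$ and the *deputy* $\delta_j$. The other colours are *ordinary*.

Choose $k$ with $q\le2^k<2q$, and number the nodes of the $k$-cube $0,\dots,2^k-1$ in binary. Give node $x$ the colour $\kappa(x)=\lfloor qx/2^k\rfloor$, and assign it to the group of that colour. Each colour has one or two nodes.

Write $i\sim j$ if $i\ne j$ and some cube edge joins groups $i$ and $j$. The nodes of a group form an interval of length $(1+o(1))2^k/B$, and their neighbours lie in $2k$ translates of that interval. So each $j$ has $O(\ell)$ indices $i\sim j$. Define the thin sets of slots
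$$T=\bigcup_jV_j\times\{\beta_j,\delta_j\},\qquad X_0=\bigcup_jV_j\times\bigl(K_j\cup\{\beta_i:i\sim j\}\bigr)\supseteq T .$$

**Proposition 12.** *Let $X\supseteq X_0$ be a thin set of good elements. There is a thin multiset $\mathcal Q$ of tiles with cells in $E_2$ with the following property. Whenever $T\subseteq Y\subseteq X$ and $Y\setminus T$ is divisible, there are a set $Y_0\subseteq X_0$ and a vector $\Phi$ with $|\Phi|\le\mathcal Q$ such that $Y-Y_0=\partial\Phi$.*

*Proof.* Assign a colour $\alpha(e)$ to each cell $e\in X$, using the colours as evenly as possible. The tiles $[e,\alpha(e)]$ form a thin set, which we include in $\mathcal Q$. Given $Y$, put
$$d=(Y\setminus T)-\sum_{e\in Y\cap E}\partial[e,\alpha(e)].$$
This vector is divisible and has no cell part. So each $d_\alpha$ is balanced and $\sum_\alpha d_\alpha=0$. Also $|d|\le a$, for a thin multiset $a$ of good slots that does not depend on $Y$.

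Say that colour $\alpha$ initially *holds* the vector $T_\alpha+d_\alpha$. *Sending* $y$ from $\alpha$ to $\beta$ subtracts $y$ from the first holding and adds it to the second. The holdings always sum to $2$ at every good vertex.

We will specify channels, independent of $Y$, that satisfy the hypotheses of Proposition 9. Along each we send one vector, within its capacity and of cost $\tilde O(m)$. It suffices to make the final holdings the colour parts of a set $Y_0\subseteq X_0$.

**Step 1: cancelling $d$.** Choose one node of each colour as its *home*. Choose a *hub* node for each good vertex, using each node at most three times.

For each member $(v,\alpha)$ of $a$, fix a walk from the home of $\alpha$ to the hub of $v$, using the random routing of Valiant and Brebner [20]. That is, pick a uniformly random node, and join both ends to it by correcting coordinates in order. Each node is an end of $\tilde O(m)$ walks. By translation symmetry, the expected number of walks through any node is $\tilde O(m)$. By Chernoff's bound, we may fix the walks so that every node lies on $\tilde O(m)$ of them.

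Route $d_\alpha(v)$ units along the walks belonging to $(v,\alpha)$, with at most one positive or negative unit on each. For each $v$ this gives an integer flow $f_v$. The contributions at the hub cancel. So $f_v$ has net outflow $d_\alpha(v)$ at the home of $\alpha$, and zero at nodes that are not homes.

We now add circulations to the $f_v$ so that, on every cube edge $xy$, the vector $z_{xy}=(f_v(xy))_v$ is balanced.

* In Case L, let $F_1,F_2,F_3$ be the sums of the $f_v$ over the three kinds. They have the same net outflows, since each $d_\alpha$ is balanced. It suffices to subtract the circulations $F_1-F_3$ and $F_2-F_3$ from the totals of the first two kinds.
* In Case S, the net outflows of $F=\sum_vf_v$ are divisible by $3$. Round $F/3$ to an integer flow $F'$ with the same net outflows. It suffices to subtract the circulation $F-3F'$ from the total.

By Lemma 11, these circulations are combinations of squares with coefficients $\tilde O(m)$. In advance, assign to each square one good vertex of each kind, using each vertex $O(\ell^2)$ times. Subtract each required multiple of a square from $f_v$, where $v$ is its assigned vertex of the relevant kind.

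Each walk has length at most $2k$, and each cube edge lies in fewer than $k$ squares. Hence $|z_{xy}|\le b_{xy}$ for vectors $b_{xy}$, independent of $Y$, with
$$\|b_{xy}\|=\tilde O(m),\qquad\sum_{xy}b_{xy}(v)=\tilde O(m)\quad\text{for each }v.$$

Orient the cube edges. For each edge $xy$, with $x$ in group $j$, choose a representative $h_{xy}$ of $z_{xy}$ in $V_j'$. Each ward serves $O(\ell m)$ edges. So, by always avoiding its $\lfloor m/2\rfloor$ most used vertices, we use each vertex $O(\ell)$ times.

Send $z_{xy}-h_{xy}$ from $\kappa(x)$ to $\kappa(y)$, along a channel of capacity $b_{xy}+V_j'$. Colour $\alpha$ now holds $T_\alpha+J_\alpha$, where $J_\alpha$ is a signed sum of $O(\ell)$ triples. For $\alpha\in K_i$, each of these triples lies in $V_i$ or in a block $V_j$ with $j\sim i$. Moreover,
$$\sum_\alpha|J_\alpha(v)|=O(\ell)\quad\text{for each }v.\tag{3}$$

**Step 2: ordinary colours and deputies.** Fix $j$. Let $I$ be a set of at most $m$ ordinary colours of $K_j$, and fix a ward. Form the $4$-uniform hypergraph with edges $\{\alpha\}\cup h$, where $\alpha\in I$ and $h$ is a representative of $J_\alpha$ in that ward. It has $(1+o(1))|I|m^3/N$ edges, degrees at most $(1+o(1))m^3/N$, and codegrees at most $m=o(m^3/N)$. By Theorem B, all but $o(m)$ colours $\alpha\in I$ can be given pairwise disjoint representatives $h_\alpha$.

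Take disjoint sets $I_1,I_2,I_3$ of ordinary colours of $K_j$, each of size at most $m$. Choose them so that $I_1$ and $I_2$ have size $(1-o(1))m$ and only $o(m)$ colours of $K_j$ are omitted. Apply the preceding paragraph to $I_1$ in $V_j'$, and separately to $I_2$ and to $I_3$ in $V_j''$.

Let $R_j$ be the set of vertices of $V_j$ not covered by the triples obtained for $I_1$ and $I_2$. It is balanced and has size $o(m)$.

All further triples chosen in $V_j$ are called *late*. There will be only $o(m)$ of them. By richness, we can therefore choose them in $V_j'\setminus R_j$ and pairwise disjoint.

Give each remaining ordinary colour $\alpha$ a late representative $h_\alpha$ of $J_\alpha$. Give the deputy a late representative $h_{\delta_j}$ of $(V_j\setminus R_j)+J_{\delta_j}$. Put
$$y_\alpha=J_\alpha-h_\alpha\quad(\alpha\text{ ordinary}),\qquad y_{\delta_j}=(V_j\setminus R_j)+J_{\delta_j}-h_{\delta_j}.$$

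Arrange $K_j$ in a fixed path ending at the banker. Along each edge of the path, send the sum of the $y_\alpha$ over all colours preceding that edge. This sum has cost $O(\ell m)$. By (3), it fits within a capacity that is $O(\ell)$ on $V_j\cup\bigcup_{i\sim j}V_i$ and zero elsewhere.

Now each ordinary colour $\alpha$ holds $h_\alpha$, and the deputy holds $R_j+h_{\delta_j}$.

**Step 3: bankers.** For $j\ne i$, the banker $\beta_i$ now holds on $V_j$ the restriction $z_{ij}$ of $\sum_{\alpha\in K_i}J_\alpha$. This vector is a signed sum of triples, so it is balanced. Its entries are $O(\ell)$, and it vanishes unless $i\sim j$.

For each $i\sim j$, choose a late representative $h_{ij}$ of $z_{ij}$ in $V_j'$. Send $z_{ij}-h_{ij}$ from $\beta_i$ to $\beta_j$, along a channel of capacity $O(\ell)$ on $V_j$. The cost is $O(\ell m)$.

**Verification.** In each step, every colour is an end of $O(\ell)$ channels, every capacity has norm $\tilde O(m)$, and the capacities sum to $\tilde O(m)$ at every vertex. So Proposition 9 applies.

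Consider the final holdings on $V_j$. Each colour other than $\beta_j$ holds a $0/1$ vector there, and the corresponding slots lie in $X_0$. The set $R_j$ and the non-late triples of $I_1$ and $I_2$ cover every vertex of $V_j$ exactly once. The non-late triples of $I_3$ and the late triples together cover every vertex at most once. Since all holdings sum to $2$, the banker $\beta_j$ also holds a $0/1$ vector on $V_j$. Thus the holdings form a set $Y_0\subseteq X_0$. ∎

## 7. Proof of Theorems 1 and 3

**Step 1: slots left empty in advance.** We choose a thin set $T'$ of slots, disjoint from $X_0$, such that $\Omega\setminus(T\cup T')$ is divisible.

If $q=n+2$, split the bad vertices into balanced triples and give each triple its own two colours. Let $T'$ consist of the resulting slots.

If $q=n+3$, we are in Case S, with $|V|\equiv1$ and $q\equiv0\pmod3$. The number $t=|V^*|+3|V\setminus V^*|=(2+o(1))q$ is divisible by $3$. Take a multiset of $t$ colours in which each colour occurs once or four times. Give three of its members to each bad vertex, all these colours being distinct. Match the remaining members to the good vertices, avoiding $X_0$. Hall's theorem allows this because $X_0$ is thin. Let $T'$ consist of the resulting slots.

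In both cases each vertex has exactly $n$ slots outside $T\cup T'$, and each colour part of $\Omega\setminus(T\cup T')$ is balanced.

**Step 2: reserve and absorber.** Put each good element outside $X_0\cup T'$ into a set $X_1$, independently with probability $1/B$. Every good element lies in $(1-o(1))n$ good tiles whose other elements avoid $X_0\cup T'$, and these tiles are otherwise disjoint. By Chernoff's bound, we may assume that $X_1$ is thin and that

$(\ast)$ every good element lies in at least $n/(2B^3)$ tiles whose other three elements are in $X_1$.

Apply Lemma 5 to extend each element of $(X_0\setminus T)\cup X_1$ to a good tile, using three new elements outside $X_0\cup X_1\cup T'$. The anchors are the points of the element being extended. Let $X$ be the union of $T$ and these disjoint tiles. Then $X$ is a thin set of good elements, and $X\setminus T$ is tileable.

Apply Proposition 12 to $X$, obtaining $\mathcal Q$. Then apply Proposition 6 with $U_0=X\cup T'$, obtaining $A$. Call the elements of $X\cup T'\cup A$ *used*. The set of unused elements is divisible, and it remains so whenever we use a tile inside it.

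**Step 3: covering the bad elements.** First consider the unused bad cells that do not have exactly one bad vertex. Every vertex lies in $o(n)$ of them. Cover them one by one with unused tiles. At least $n/2$ colours are always available, and we choose the one used least so far in this step. Each colour is then used $o(n)$ times.

Next take the bad vertices $u$ in turn. By divisibility, $u$ has equally many unused cells and unused slots, and there are $(1-o(1))n$ of each. Join such a cell $e$ to such a slot $(u,\alpha)$ if the tile $[e,\alpha]$ is entirely unused.

The other two vertices of $e$ are good, and the used elements have load $o(n)$ at every good vertex. They also have load $o(n)$ at every colour, since each bad vertex contributes at most one new tile of each colour. So every node of this bipartite graph has only $o(n)$ non-neighbours. Hall's theorem gives a perfect matching, and we use the corresponding tiles, which are disjoint.

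Let $R$ be the set of elements still unused at the end. It is divisible and consists of good elements. Its complement has load $o(n)$ at every good vertex and every colour. Hence

$(\ast\ast)$ for each $x\in R$, all but $o(n)$ tiles through $x$ lie inside $R$.

**Step 4: regularisation.** Let $z$ be a real vector on $V$ with sum $\sigma$. In Case L, assume that its sums over the three kinds are equal. Define
$$(\Gamma z)(e)=\frac1n\Bigl(\sum_{v\in e}z(v)-\frac{2\sigma}{3n}\Bigr)\ \text{ in Case L},\qquad(\Gamma z)(e)=\frac1{n-1}\Bigl(\sum_{v\in e}z(v)-\frac\sigma n\Bigr)\ \text{ in Case S}.$$
Direct summation gives $\partial\Gamma z=z$, and $\|\Gamma z\|_\infty=O(\|z\|_\infty/n)$.

Let $\mathcal L$ be the real span of the divisible vectors. For $y\in\mathcal L$, give the tile $[e,\alpha]$ the weight
$$(\Lambda y)[e,\alpha]=(\Gamma y_\alpha)(e)+\frac1q\,(y_E-\Gamma\partial y_E)(e).$$
Then $\partial\Lambda y=y$ and $\|\Lambda y\|_\infty=O(\|y\|_\infty/n)$.

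Start with the weighting $w$ that gives $1/n$ to each tile inside $R$. The error $y=R-\partial w$ lies in $\mathcal L$ and is supported on $R$. By $(\ast\ast)$, $\|y\|_\infty=o(1)$.

Add to $w$ the restriction of $\Lambda y$ to the tiles inside $R$. The new error again lies in $\mathcal L$ and is supported on $R$. At $x\in R$, it is the sum of $\Lambda y$ over the $o(n)$ tiles through $x$ that are not inside $R$. Its maximum norm is therefore $o(1)\|y\|_\infty$.

Iterating and passing to the limit gives weights $w=(1+o(1))/n$ on the tiles inside $R$ with $\partial w=R$. Keep each such tile $\tau$ independently with probability $nw(\tau)/2$. By Chernoff's bound, we obtain a hypergraph $G_1$ on $R$ with all degrees within $n^{0.6}$ of $n/2$.

**Step 5: nibble and absorption.** Let $G_2$ consist of the tiles with one element in $R$ and three in $X_1$, and put $\Delta=\lceil n/2+n^{0.6}\rceil$. By $(\ast)$, every element of $R$ has $G_2$-degree at least $n/(2B^3)\ge\Delta^{1-\eta}$. Since $X_1$ is thin, each of its elements has $G_2$-degree $\tilde O(m)\le\Delta$. Theorem A gives disjoint tiles covering $R$ and part of $X_1$.

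Let $Y$ be the part of $X$ that these tiles leave uncovered. Then $X_0\subseteq Y$. The set $Y\setminus T$ is obtained from $\Omega\setminus(T\cup T')$ by removing tileable sets, so it is divisible. Proposition 12 gives a set $Y_0\subseteq X_0$ with $Y\setminus Y_0=\partial\Phi$ and $|\Phi|\le\mathcal Q$. By Proposition 6, the set $A\cup(Y\setminus Y_0)$ is tileable.

We have now tiled all of $\Omega$ except the slots in $Y_0\cup T'$. In particular, every cell lies in exactly one tile. This is a proper colouring of $E$ with $q$ colours, which proves Theorems 1 and 3. ∎
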